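\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\DeclareMathOperator{\Aff}{Aff}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\tr}{tr}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Lg}{\mathfrak{g}}
\newcommand{\Lm}{\mathfrak{m}}
\newcommand{\Ln}{\mathfrak{n}}
\newcommand{\CS}{\mathcal{S}}
\renewcommand{\phi}{\varphi}

\begin{document}

\title[Universality of Milnor's problem]{Universality of Milnor's problem on complete affine structures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Milnor's problem asks which torsion-free virtually polycyclic groups are fundamental groups of closed complete affine manifolds. We show that it contains every system of polynomial equations. To such a system we attach a torsion-free virtually nilpotent group which has an affine crystallographic action over a field $k\subseteq\R$ if and only if the system has a solution in $k$. It follows that Milnor's problem for virtually nilpotent groups is complete for the existential theory of the reals, and that some closed complete affine manifolds carry no integral affine structure.
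\end{abstract}

\maketitle

\section{Introduction}

Flat torsion-free connections on a Lie group which are invariant under left translations can be described by a product on its Lie algebra. Through this description, several existence questions of affine geometry become questions about nonassociative algebras. See \cite{BUR2} for a survey.

\begin{defi}
A \emph{left symmetric structure} on a Lie algebra $\Lg$ is a bilinear product such that
\begin{align}
x\cdot y-y\cdot x&=[x,y],\label{ls1}\\
x\cdot(y\cdot z)-y\cdot(x\cdot z)&=[x,y]\cdot z\label{ls2}
\end{align}
for all $x,y,z\in\Lg$. It is \emph{complete} if all operators $R(x)\colon y\mapsto y\cdot x$ are nilpotent. It is \emph{$A$-invariant}, for a group $A\subseteq\Aut(\Lg)$, if $A$ preserves the product.
\end{defi}

Complete left symmetric structures correspond to simply transitive affine actions of simply connected Lie groups \cite{FG,SEG}. The discrete counterpart of such an action is the following.

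\begin{defi}
An \emph{affine crystallographic action} of a group $\Gamma$ is a homomorphism $\rho\colon\Gamma\to\Aff(\R^n)$ giving a properly discontinuous and cocompact action on $\R^n$. It is \emph{defined over} a subfield $k\subseteq\R$ if $\rho(\Gamma)\subseteq\Aff(k^n)$.
\end{defi}

Milnor \cite{MIL} asked whether every torsion-free virtually polycyclic group has such an action. This holds for virtually $3$-step nilpotent groups \cite{SCH,LEE}. Benoist \cite{BEN} found a nilpotent group for which it fails, and further examples followed in \cite{BG,BUR}. What has remained is to determine the groups, or the Lie algebras, for which the answer is positive. For nilpotent Lie algebras completeness is not the obstacle, by a theorem of Mizuhara \cite{MIZ}, and Burde, Dekimpe and Vercammen \cite{BDV} proved the analogous statement for LR-structures. For the existence question itself there are sufficient conditions, involving derivations or cohomology classes, see \cite{BUR2,BUR3}.

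The aim of this paper is to show that the existence question is as general as an algebraic question can be.

\begin{thm}\label{main}
Let $\CS$ be a finite system of polynomial equations with integer coefficients. There is a finitely generated torsion-free group $\Gamma$, with a nilpotent subgroup of finite index and of class at most $8$, such that for every subfield $k\subseteq\R$ the following are equivalent.
\begin{itemize}
\item[(a)] $\Gamma$ has an affine crystallographic action defined over $k$.
\item[(b)] $\CS$ has a solution in $k$.
\end{itemize}
\end{thm}

Thus any criterion for affine crystallographic groups has to decide the solvability of arbitrary real polynomial systems. This can be made precise. A finitely generated torsion-free virtually nilpotent group determines a rational nilpotent Lie algebra $\Lg$ and a finite group $A\subseteq\Aut(\Lg)$, see section~\ref{cryst}. We take as input the structure constants of $\Lg$ and matrices generating $A$. Recall that $\exists\R$ is the class of decision problems which reduce in polynomial time to the solvability of polynomial equations over $\R$. It contains NP, see \cite{SS}.

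\begin{cor}\label{cor1}
It is $\exists\R$-complete to decide whether a finitely generated torsion-free virtually nilpotent group has an affine crystallographic action. Deciding whether it has one defined over $\Q$ is equivalent to Hilbert's tenth problem over $\Q$.
\end{cor}

The theorem also shows that the arithmetic of complete affine manifolds is unrestricted. An affine structure is called \emph{integral} if its linear holonomy is conjugate into $\GL_n(\Z)$.

\begin{cor}\label{cor2}
For every number field $K\subseteq\R$ there is an affine crystallographic group which has an affine crystallographic action over $k\subseteq \R$ if and only if $K$ embeds in $k$. Moreover, there is a closed manifold with a complete affine structure which has no integral affine structure, complete or not.
\end{cor}

The proof starts from the Lie algebra spanned by the matrix units $e_{uv}$, $u<v$, of a partially ordered set. A left symmetric structure respecting the matrix units places the points of this set on an affine line. We glue many copies of this Lie algebra along Heisenberg subalgebras, and use a finite $2$-group of automorphisms to force midpoints and equal ratios on the line. These suffice to add and to multiply.

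Encoding equations by configurations of points goes back to von Staudt. It is the basis of the universality theorems of Mn\"ev \cite{MN} and of Kapovich and Millson \cite{KM}, which served as our model. We also use the classical construction of a left symmetric structure from an invertible derivation, see \cite{BUR2}. For the passage between groups and invariant structures see \cite{DEK,FGH,GS}. Completeness and field extensions for the related post-Lie structures are studied in \cite{DO}.

The finite group is essential to our argument. We do not prove Theorem~\ref{main} with $\Gamma$ nilpotent, and we do not claim that the bound $8$ is optimal. All Lie algebras below are finite-dimensional, and $k$ is a field of characteristic zero.

\section{Crystallographic actions}\label{cryst}

Let $\Lg$ be a nilpotent Lie algebra over $\Q$, let $G$ be the simply connected Lie group of $\Lg\otimes\R$, and put $G(\Q)=\exp\Lg$. Let $A\subseteq\Aut(\Lg)$ be finite. We say that a subgroup $\Gamma\subseteq G(\Q)\rtimes A$ is \emph{of type} $(\Lg,A)$ if $\Gamma_0=\Gamma\cap G$ is a lattice in $G$ and $\Gamma$ projects onto $A$. Every finitely generated torsion-free virtually nilpotent group arises in this way, see \cite{DEK}. We need two known results.

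\begin{thm}[\cite{FGH}]\label{fgh}
A closed affine manifold with nilpotent fundamental group is complete if and only if it has a parallel volume form. An affine crystallographic action of a lattice in $G$ is unipotent, and it extends uniquely to a simply transitive unipotent affine action of $G$.
\end{thm}

\begin{thm}[\cite{SEG}]\label{seg}
A left symmetric structure is complete if and only if $\tr R(x)=0$ for all $x$. Over $\R$ this holds if and only if the affine action of the simply connected group obtained by integrating $x\mapsto(y\mapsto x+x\cdot y)$ is simply transitive.
\end{thm}

The next statement is standard, but we have to keep track of the field.

\begin{prop}\label{transl}
Let $\Gamma$ be of type $(\Lg,A)$ and let $k\subseteq\R$. Then $\Gamma$ has an affine crystallographic action defined over $k$ if and only if $\Lg\otimes k$ has an $A$-invariant complete left symmetric structure.
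\end{prop}

\begin{proof}
Let $\rho$ be such an action. Extend $\rho|_{\Gamma_0}$ to $G$ by Theorem~\ref{fgh}. By uniqueness of the extension, $\rho(\gamma)\rho(g)\rho(\gamma)^{-1}=\rho(\gamma g\gamma^{-1})$ for $\gamma\in\Gamma$ and $g\in G$. Hence $\rho$ extends to $G\Gamma=G\rtimes A$. The logarithm of a unipotent matrix over $k$ has entries in $k$, and $\log\Gamma_0$ spans $\Lg$. So $d\rho$ is defined over $k$, and $\rho(G(\Q)\rtimes A)\subseteq\Aff(k^n)$.

The barycentre of an $A$-orbit in $k^n$ is fixed by $A$. Take it as origin, and let $\theta(x)$ and $M(x)$ be the translation part and the linear part of $d\rho(x)$. Then $\theta\colon\Lg\otimes k\to k^n$ is bijective, and $x\cdot y=\theta^{-1}M(x)\theta(y)$ is a complete left symmetric structure. Each $\alpha\in A$ acts linearly, with
\[
\rho(\alpha)\theta(x)=\theta(\alpha x),\qquad \rho(\alpha)M(x)\rho(\alpha)^{-1}=M(\alpha x).
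\]
Hence the product is $A$-invariant.

Conversely, an $A$-invariant complete structure gives a simply transitive action of $G$ on $\Lg\otimes\R$. Together with the linear action of $A$ it gives a transitive action of $G\rtimes A$ with finite stabilizers. Its restriction to $\Gamma$ is crystallographic. By Theorem~\ref{fgh} the action of $G$ is unipotent, so the exponential series terminate and $\Gamma$ acts with coefficients in $k$.
\end{proof}

\section{Configurations on a line}

In this section we turn $\CS$ into a finite partially ordered set $P$. By introducing variables for intermediate results, we may assume that all equations of $\CS$ have one of the forms
\[
X=1,\qquad X+Y=Z,\qquad XY=Z.
\]
This takes polynomial time and does not affect solvability in any field. We add variables $O,E,F,I$ and the equations
\[
O+O=O,\qquad E+E=F,\qquad F+F=I,
\]
and we replace each equation $X=1$ by $X+O=I$. The construction will force $E=\frac14$. For each equation $XY=Z$ we add three variables $V,U,U'$ and the equations $X+V=U$ and $I+V=U'$.

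Every point of $P$ will be \emph{even}, \emph{lower}, \emph{middle} or \emph{upper}. Certain ordered triples of points will be \emph{marked triangles}. A marked triangle is either \emph{halving}, or it is \emph{paired} with one other marked triangle. A \emph{register} is an ordered pair of distinct points, both lower or both upper, which is labelled by a variable. We build $P$ from the following pieces, each with its own new points.

\smallskip
\emph{The spine.} It consists of points $s_0,\ldots,s_8$ and the four halving triangles $(s_{2i-2},s_{2i-1},s_{2i})$. The points $s_{2i}$ are the even points of $P$. The points $s_1,s_3$ are lower and $s_5,s_7$ are upper. We add lower points $r_1,r_3$ and upper points $r_5,r_7$, which do not belong to the spine. The four registers $(s_i,r_i)$ have label $O$, and the registers $(r_3,r_1)$ and $(r_7,r_5)$ have label $E$.

\smallskip
\emph{Sums.} For each equation $X+Y=Z$ we take three lower points $u,v,w$, and registers $(u,v)$, $(v,w)$, $(u,w)$ with labels $X,Y,Z$.

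\smallskip
\emph{Products.} A \emph{ratio cell} with labels $(X,X',Y)$ has lower points $p_1,\ldots,p_4$, upper points $q_1,\ldots,q_4$ and middle points $m,m'$. The triangles $(p_1,m,q_1)$ and $(p_3,m',q_3)$ are halving, and $(p_2,m,q_2)$ is paired with $(p_4,m',q_4)$. The registers $(p_1,p_2)$, $(p_3,p_4)$, $(q_4,q_2)$ have labels $X,X',Y$, and the registers $(q_1,q_2)$, $(q_3,q_4)$, $(p_4,p_2)$ have label $O$.

For each equation $XY=Z$ we take two ratio cells, with labels $(X,U,Y)$ and $(I,U',Z)$. We add a register with label $O$ made of their two points $p_2$, and another one made of their two points $q_2$.

\smallskip
\emph{Links.} For each variable, list the registers above which carry it as label, and join any two consecutive ones by a link. A link from $R$ to $R'$ is a sequence of pairs $R=R_0,R_1,\ldots,R_l=R'$ with $l=3$ or $l=4$, which are alternately lower and upper. The pairs $R_1,\ldots,R_{l-1}$ consist of new points, called \emph{link points}. For any two consecutive pairs, say $(p,p')$ lower and $(q,q')$ upper, we add a middle point $m$ and the halving triangles $(p,m,q')$ and $(p',m,q)$.

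\smallskip
We order $P$ by the relations $p<m<q$ for all marked triangles $(p,m,q)$, together with $s_0\le u\le s_8$ for all $u$. Give $s_i$ the rank $i$, and give the other lower, middle and upper points the ranks $3$, $4$ and $5$. The relations increase the rank. So they generate a partial order, whose chains have length at most $8$. Distinct middle points are incomparable.

Corresponding points of two paired triangles are called \emph{twins}. Twins are incomparable. A \emph{class} is a pair of twins or a single point without twin. Each class $J$ of middle points belongs to exactly two halving triangles. We call their four outer points the \emph{ends} of $J$.

\begin{lem}\label{comb}
The following hold.
\begin{itemize}
\item[(a)] If $(p,m,q)$ is marked, then $m$ is the only point strictly between $p$ and $q$. Distinct marked triangles share at most one point.
\item[(b)] Given a lower class and an upper class, there is at most one middle class having an end in each. There is none if they are the classes of the outer points of a paired triangle.
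\item[(c)] For each middle class, either both lower ends or both upper ends have no twin.
\item[(d)] A class contains ends of at most $14$ middle classes.
\end{itemize}
\end{lem}

\begin{proof}
For a middle point in a link, both lower ends or both upper ends are link points. A link point in $R_i$ is an end of exactly two middle points. Their ends of the opposite kind form $R_{i-1}$ and $R_{i+1}$, and one of these pairs consists of link points. The middle class of a ratio cell has the ends $p_1,p_3,q_1,q_3$, which have no twins and are not link points. This gives (b) and (c). It also shows that a lower and an upper point lie in marked triangles with at most one common middle point.

Statement (a) is clear for the triangles of the spine. For the other triangles it follows from what we just saw, unless $p$ or $q$ belongs to the spine. If $p$ does, then $q$ is a link point. The lower ends of the two middle points below $q$ are $p$, a point $r_i$ and two link points. So no further chain leads from $p$ to $q$. The case that $q$ belongs to the spine is symmetric.

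Finally, a point lies in at most three registers, and a register lies in at most two links. Hence a point is an end of at most seven middle classes, which proves (d).
\end{proof}

\begin{defi}
A \emph{realization} of $P$ over $k$ is a map $z\colon P\to k$ with $z_{s_0}=0$ and $z_{s_8}=1$, for which there are scalars $\sigma_T$ such that
\begin{equation}\label{ratio}
z_m-z_p=\sigma_T(z_q-z_p)
\end{equation}
for all marked triangles $T=(p,m,q)$. We require that $\sigma_T=\frac12$ if $T$ is halving, and that $\sigma_T=\sigma_{T'}$ if $T$ is paired with $T'$. The realization is \emph{generic} if $z_u\ne z_v$ whenever $u<v$. The \emph{value} of a register $(u,v)$ is $z_u-z_v$.
\end{defi}

\begin{prop}\label{real}
In any realization over $k$ the value of a register depends only on its label, and these values give a solution of $\CS$. Every solution of $\CS$ in $k$ comes from a generic realization over $k$.
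\end{prop}

\begin{proof}
The two halving triangles at a middle point of a link give $z_p+z_{q'}=z_{p'}+z_q$, that is, $z_p-z_{p'}=z_q-z_{q'}$. So the value of a register depends only on its label, and we denote it by the same letter. All equations $X+Y=Z$ then hold, and in particular $O=0$. The spine gives
\[
1=z_{s_8}=2(z_{s_7}-z_{s_5})+2(z_{s_3}-z_{s_1})=4E,
\]
so that $I=1$.

In a ratio cell put $h=z_{q_2}-z_{p_2}$ and $\tau=2\sigma_T-1$, where $T$ is one of its paired triangles. Then $z_{q_4}-z_{p_4}=h+Y$. Computing $2z_m$ and $2z_{m'}$ from both of their triangles, we find
\begin{equation}\label{cell}
X=\tau h,\qquad X'=\tau(h+Y).
\end{equation}
Hence $(X'-X)h=XY$. The two cells attached to an equation $XY=Z$ have the same $h$. They give $Vh=XY$ and $Vh=Z$, so this equation holds as well.

Conversely, take a solution in $k$ and parameters $t\in k$, $h\in k^*$. Put $O=0$, $E=\frac14$, $F=\frac12$, $I=1$, and put $V=Z/h$ for each equation $XY=Z$. All variables now have values of the form $c+c'h^{-1}$, with $c,c'\in k$ independent of $t$ and $h$. Place each lower point at $t$ plus such a value, and each upper point at $t+h$ plus such a value, so that every register, and every pair in a link, has the required value. This can be done in each piece separately, with
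\[
z_{s_1}=z_{p_2}=t,\qquad z_{s_5}=z_{q_2}=t+h.
\]
The halving triangles then determine the middle and the even points consistently. We get $z_{s_2}=2t$, $z_{s_4}=\frac12$, $z_{s_6}=2t+2h-\frac12$ and $z_{s_8}=1$. In each ratio cell \eqref{cell} holds with $\tau=X/h$. So $z$ is a realization.

The part of $z_u$ which is linear in $(t,h)$ equals $t$, $t+\frac h2$ and $t+h$ for lower, middle and upper points. It equals $2t$ for $s_2$, $2t+2h$ for $s_6$, and $0$ for $s_0,s_4,s_8$. Comparable points with the same linear part occur only within $\{s_1,s_3\}$, $\{s_5,s_7\}$ and $\{s_0,s_4,s_8\}$, where the differences are nonzero constants. Hence for $u<v$ the difference $z_v-z_u$ is a nonzero rational function of $(t,h)$. Since $k$ is infinite, $z$ is generic for a suitable choice of $t$ and $h$.
\end{proof}

\section{Nilpotent Lie algebras}

Let $\Lm$ be the rational Lie algebra with basis $e_{uv}$, for $u<v$ in $P$, in which the only nonzero brackets of basis vectors are
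\[
[e_{uv},e_{vw}]=-[e_{vw},e_{uv}]=e_{uw}.
\]
Each marked triangle spans a Heisenberg subalgebra.

Choose a finite vector space $B$ over $\F_2$ and a family of elements of $B$, one for each halving triangle and one for each couple of paired triangles, such that
\begin{equation}\label{indep}
\text{any at most $64$ members of the family are linearly independent.}
\end{equation}
For instance, take distinct vectors $(1,\lambda,\ldots,\lambda^{63})$ in $B=\F_{2^\nu}^{64}$, with $\nu$ as small as possible. Then $|B|$ is bounded by a polynomial in $|P|$. We write $\beta_T$ for the element belonging to $T$.

For each $a\in B$ take a copy $\Lm^a$ of $\Lm$, with basis $e^a_{uv}$. Let $\Ln$ be the vector space obtained from $\bigoplus_a\Lm^a$ by the following identifications, for all $a\in B$. If $T=(p,m,q)$ is halving and $\beta=\beta_T$, then
\begin{equation}\label{glue1}
e^a_{pm}=e^{a+\beta}_{mq},\qquad e^a_{mq}=e^{a+\beta}_{pm},\qquad e^a_{pq}=-e^{a+\beta}_{pq}.
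\end{equation}
If $T=(p,m,q)$ is paired with $(p',m',q')$ and $\beta=\beta_T$, then
\begin{equation}\label{glue2}
e^a_{pm}=e^{a+\beta}_{p'm'},\qquad e^a_{mq}=e^{a+\beta}_{m'q'},\qquad e^a_{pq}=e^{a+\beta}_{p'q'}.
\end{equation}
By Lemma~\ref{comb}(a), each $e^a_{uv}$ is identified with at most one other such vector, up to sign. So each $\Lm^a$ embeds in $\Ln$, and $\Ln$ is the direct sum of the distinct lines $\Q e^a_{uv}$.

Call a bilinear product on $\Lm\otimes k$ \emph{admissible} if it has two properties. First, the product of $e_{uv}$ and $e_{xy}$ is a multiple of $e_{uy}$ if $v=x$, a multiple of $e_{xv}$ if $y=u$, and zero otherwise. Second, the identifications \eqref{glue1} and \eqref{glue2} are isomorphisms between the three-dimensional subalgebras involved. The Lie bracket is admissible.

\begin{lem}\label{gluing}
An admissible product induces a product on $\Ln\otimes k$, for which the copies $\Lm^a\otimes k$ are subalgebras, and basis vectors lying in no common copy have product zero. It satisfies every multilinear identity of degree at most three which holds in $\Lm\otimes k$. Any product of nine elements vanishes.
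\end{lem}

\begin{proof}
Two distinct copies meet only if their indices differ by some $\beta_T$. They then meet in the span of one triangle, or of two paired triangles without common point. On this intersection their products agree, so the product on $\Ln\otimes k$ is well defined.

Let $x,y,z$ be basis vectors such that $(xy)z$ or $z(xy)$ is nonzero. Then $x$ and $y$ lie in a copy $\Lm^a$, and $xy$ is a multiple of some $e^a_{uw}$ with a point strictly between $u$ and $w$. This vector lies in a common copy with $z$. If that copy is not $\Lm^a$, then $u$ and $w$ are the outer points of a marked triangle along which the two copies are glued. By Lemma~\ref{comb}(a), $x$ and $y$ belong to this triangle. In either case $x,y,z$ lie in one copy. So for any three basis vectors, either an identity of degree three can be checked inside one copy, or all of its terms vanish. The same is clear in degree two.

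Finally, assign to $e^a_{uv}$ the maximal length of a chain from $u$ to $v$. This number is respected by the identifications, is superadditive under products, and lies between $1$ and $8$.
\end{proof}

In particular $\Ln$ is a nilpotent Lie algebra of class at most $8$. The group $B$ acts on it by the automorphisms $e^a_{uv}\mapsto e^{a+b}_{uv}$. We now construct diagonal automorphisms. For a function $\phi\colon B\to\F_2$ and $b\in B$, write $\phi^b(a)=\phi(a+b)$ and $\partial_b\phi=\phi+\phi^b$.

\begin{defi}
A \emph{sign function} is a family $f=(f_u)_{u\in P}$ of functions $B\to\F_2$ such that
\begin{align}
\partial_{\beta_T}f_m&=f_p+f_q^{\beta_T}&&\text{if $T=(p,m,q)$ is halving},\label{sg1}\\
f_{u'}&=f_u^{\beta_T}&&\text{if $u\in T$ has the twin $u'$ and $T$ is paired}.\label{sg2}
\end{align}
\end{defi}

These conditions ensure that $e^a_{uv}\mapsto(-1)^{f_u(a)+f_v(a)}e^a_{uv}$ respects \eqref{glue1} and \eqref{glue2}. It is then an automorphism of $\Ln$. Such automorphisms form an elementary abelian $2$-group $D$, which is normalized by $B$. We put
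\[
A=D\rtimes B\subseteq\Aut(\Ln).
\]
The \emph{weight} of a set of points $\Xi\subseteq P$ in the copy $a$ is the linear form $f\mapsto\sum_{u\in\Xi}f_u(a)$ on the space of sign functions. Thus $D$ acts on $e^a_{uv}$ through the weight of $\{u,v\}$ in the copy $a$. Weights add under any $D$-invariant product.

Let $\beta_1,\ldots,\beta_4$ be the elements belonging to the triangles of the spine, in their natural order, and put $b_i=\beta_1+\cdots+\beta_i$ and $b_0=0$. For a middle class $J$, let $B_J$ be spanned by the elements belonging to its two halving triangles. For a lower or upper class $C$, let $B_C$ be the sum of those $B_J$ for which $J$ has an end in $C$. By Lemma~\ref{comb}(d), $B_C$ is spanned by at most $28$ of the $\beta_T$. Consequently, \eqref{indep} covers all uses of linear independence below.

\begin{lem}\label{signs}
There are sign functions $f$ of the following four kinds.
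\begin{itemize}
\item[(a)] For any $\phi$, one with $f_{s_{2i}}=\phi^{b_i}$ for all $i$, which vanishes at all other points.
\item[(b)] For a middle point $m$ with class $J$ and a $B_J$-invariant $\phi$, one with $f_m=\phi$, which vanishes outside $J$.
\item[(c)] For a lower or upper point $u$ with class $C$ and a $B_C$-invariant $\phi$, one with $f_u=\phi$, which vanishes at $s_0$ and at all lower and upper points outside $C$. If $\phi$ is constant, it vanishes at all even points. If $u=s_1$, then $f_{s_{2i}}=\phi^{b_i}+\phi^{b_i+\beta_1}$ for $i\ge1$.
\item[(d)] For $a\in B$ and the two halving triangles $T=(p,m,q)$ and $T'$ of a middle class, one such that $f_p+f_q$ is $1$ at $a$, and is $0$ at $a+\beta_{T'}$ and at $a+\beta_{T'}+\beta_T$.
\end{itemize}
\end{lem}

\begin{proof}
On the spine, \eqref{sg1} reads
\begin{equation}\label{rec}
f_{s_{2i}}=f_{s_{2i-2}}^{\beta_i}+\partial_{\beta_i}f_{s_{2i-1}}.
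\end{equation}
This gives (a), and (b) is immediate.

Suppose next that $f$ is given on the lower and upper points and satisfies \eqref{sg2} there. Put $f_{s_0}=0$ and define $f$ on the other even points by \eqref{rec}. Let $J$ be a middle class with $B_J=\langle\beta,\beta'\rangle$, and assume that the functions at its ends are $B_J$-invariant. The conditions on $f$ at $J$ then amount to two equations $\partial_\beta\chi=\psi$ and $\partial_{\beta'}\chi=\psi'$ for one function $\chi$, with $B_J$-invariant right-hand sides. Choose linear forms $\ell,\ell'$ on $B$ which restrict to the basis dual to $\beta,\beta'$. Then $\chi=\ell\psi+\ell'\psi'$ is a solution. This proves (c).

For (d), let $J$ be the middle class in question and let $m'$ be the middle point of $T'$. By Lemma~\ref{comb}(c) there are ends $r\in T$ and $r'\in T'$ without twins. Let $B'$ be the sum of those $B_{J'}$, $J'\ne J$, for which $r$ or $r'$ is an end of $J'$. Let $f_m$ be the characteristic function of $a+B'$, and define $f$ at a twin of $m$ by \eqref{sg2}. Put $f_r=\partial_{\beta_T}f_m$ and $f_{r'}=\partial_{\beta_{T'}}f_{m'}$, and put $f=0$ at all other lower and upper points. Then \eqref{sg1} holds for $T$ and $T'$, and $f$ extends to the remaining points as before. We have $f_p+f_q=\partial_{\beta_T}f_m$. This has the stated values, since $\beta_T$ and $\beta_{T'}$ are independent modulo $B'$.
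\end{proof}

\begin{prop}\label{weights}
Let $T=(p,m,q)$ be a marked triangle and let $a\in B$.
\begin{itemize}
\item[(a)] The weight of $e^a_{pq}$ is nonzero, and its weight space in $\Ln$ is one-dimensional. The same holds for $e^a_{s_0q}$ if $q\ne s_8$.
\item[(b)] Let $\Xi$ be one of $\{s_0,p,m,q\}$, $\{s_0,p,q,s_8\}$, $\{s_0,m,q,s_8\}$, and assume that it has four elements. Then the weight of $\Xi$ in the copy $a$ is nonzero and does not occur in $\Ln$.
\end{itemize}
\end{prop}

\begin{proof}
Let $\Xi$ be $\{p,q\}$, or $\{s_0,q\}$ with $q\neq s_8$, or one of the sets in (b). Suppose that its weight in the copy $a$ equals the weight of $\Xi'$ in the copy $a'$, where $\Xi'$ is empty or consists of two comparable points. Each of $\Xi,\Xi'$ contains at most one middle point and no pair of twins. Lemma~\ref{signs} yields three facts.
\begin{itemize}
\item[(i)] By part (a), $\{a+b_i: s_{2i}\in\Xi\}=\{a'+b_i:s_{2i}\in\Xi'\}$. In particular, $\Xi$ and $\Xi'$ have the same number of even points.
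\item[(ii)] By part (b), $\Xi$ and $\Xi'$ meet the same middle classes. If they meet $J$ in the same point, then $a+a'\in B_J$. If they meet $J$ in twins, then $a+a'\in\beta+B_J$, where $\beta$ belongs to the paired triangles.
\item[(iii)] If there are no middle points, then part (c) with $\phi=1$ shows that $\Xi$ and $\Xi'$ meet the same lower and upper classes.
\end{itemize}
It follows that $\Xi'$ is not empty, so all the weights in question are nonzero.

We first prove (b). If $T$ belongs to the spine, then $\Xi$ has at least three even points, contradicting (i). Otherwise $p$ is lower, $m$ is middle and $q$ is upper. If $s_8\in\Xi$, then (i)--(iii) force $\Xi'$ to have at least three points, which is impossible. So $\Xi=\{s_0,p,m,q\}$. Then $\Xi'$ consists of a point $s_{2i}$ and a point in the class of $m$, and $a+a'=b_i$. By (ii) and \eqref{indep} we get $i=0$, $a'=a$ and $\Xi'=\{s_0,m\}$. Hence $\{p,q\}$ has weight zero, which we have already excluded.

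For (a) we must show that the basis vector given by $\Xi'$ and $a'$ agrees up to sign with the one given by $\Xi$ and $a$. Let $f^*$ be the sign function of Lemma~\ref{signs}(c) for $u=s_1$, with $\phi$ the characteristic function of $a+B_{\{s_1\}}$. It vanishes at $s_0$ and at all upper points, and
\begin{equation}\label{star}
f^*_{s_{2i}}(a+b_i)=1\quad(i\ge1),\qquad f^*_{s_{2i}}(a)=0\quad(i\ge2).
\end{equation}

\emph{Case 1: $\Xi=\{s_{2i},s_{2l}\}$ with $i<l$.} The sum $b_i+b_l$ determines $i$ and $l$. So (i) gives $\Xi'=\Xi$, and $a'=a$ or $a'=a+b_i+b_l$. If $l=i+1$, both possibilities give the same line, by \eqref{glue1}. Otherwise $i=0$ and $l\ge2$, and \eqref{star} excludes the second possibility.

\emph{Case 2: $\Xi=\{s_0,q\}$ with $q$ upper.} Then $\Xi'=\{s_{2i},q'\}$ with $q'$ in the class $C$ of $q$, and $a'=a+b_i$. By \eqref{star} we have $i=0$, so $a'=a$. Apply Lemma~\ref{signs}(c) to $q$ and the characteristic function of $a+B_C$. The element $\beta$ which relates $q$ to a twin does not lie in $B_C$, so $q'=q$.

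\emph{Case 3: $\Xi=\{p,q\}$ with $p$ lower and $q$ upper.} Then $\Xi'=\{p',q'\}$, with $p'$ in the class $C$ of $p$ and $q'$ in the class $C'$ of $q$. Put $\delta=0$ if $p'=p$, and otherwise let $\delta$ be the element $\beta$ relating these twins. Define $\delta'$ in the same way for $q$. Lemma~\ref{signs}(c), applied to characteristic functions of cosets, gives
\[
a+a'+\delta\in B_C,\qquad a+a'+\delta'\in B_{C'}.
\]
By \eqref{indep} it follows that $\delta=\delta'$ and $a+a'+\delta\in B_C\cap B_{C'}$.

If $T$ is paired, this intersection is zero by Lemma~\ref{comb}(b), and \eqref{glue2} shows that the two vectors agree. If $T$ is halving, then one of $p,q$ has no twin by Lemma~\ref{comb}(c). Hence $\delta=0$ and $\Xi'=\Xi$. By Lemma~\ref{comb}(b) the intersection is $B_J$, where $J$ is the class of $m$. Lemma~\ref{signs}(d) now leaves only $a+a'\in\{0,\beta_T\}$, and \eqref{glue1} finishes the proof.
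\end{proof}

\section{Left symmetric structures}

To obtain a torsion-free group we have to add an abelian factor to $\Ln$. Choose a $B$-invariant generating set $S$ of $D$ and an epimorphism $\Z^r\to B$, where $r=\dim B$. Put
\[
\Lg=\Ln\oplus\Q^S\oplus\Q^r,
\]
with the last two summands central. The group $D$ acts trivially on them, while $B$ permutes the basis of $\Q^S$ and acts trivially on $\Q^r$. In this way $A\subseteq\Aut(\Lg)$.

Sign functions are the solutions of a linear system over $\F_2$ of polynomial size. We can take for $S$ the $B$-translates of a basis of $D$. So the structure constants of $\Lg$ and generators of $A$ are computable from $\CS$ in polynomial time.

We can now prove the algebraic form of our result.

\begin{thm}\label{alg}
For every field $k$ of characteristic zero the following are equivalent.
\begin{itemize}
\item[(a)] $\Lg\otimes k$ has an $A$-invariant left symmetric structure.
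\item[(b)] $\Lg\otimes k$ has an $A$-invariant complete left symmetric structure.
\item[(c)] $\CS$ has a solution in $k$.
\end{itemize}
\end{thm}

\begin{proof}
Clearly (b) implies (a). Assume that (c) holds, and let $z$ be a generic realization given by Proposition~\ref{real}. The map $d(e_{uv})=(z_v-z_u)e_{uv}$ is an invertible derivation of $\Lm\otimes k$. Put $x\cdot y=d^{-1}[x,dy]$. The derivation rule gives \eqref{ls1}, and the Jacobi identity gives \eqref{ls2}. On a marked triangle $T=(p,m,q)$ we have, by \eqref{ratio},
\[
e_{pm}\cdot e_{mq}=(1-\sigma_T)e_{pq},\qquad e_{mq}\cdot e_{pm}=-\sigma_Te_{pq}.
\]
Since $\sigma_T=\frac12$ for halving triangles and $\sigma_T=\sigma_{T'}$ for paired ones, the product is admissible. By Lemma~\ref{gluing} it induces a left symmetric structure on $\Ln\otimes k$ in which all multiplications are nilpotent. It is $B$-invariant because it is the same in all copies, and $D$-invariant because it is a multiple of the bracket on each pair of basis vectors. Extending it by zero to $\Lg\otimes k$, we obtain (b).

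Now assume that (a) holds. For $u<v<w$ let $-\sigma(u,v,w)$ be the coefficient of $e^a_{uw}$ in $e^a_{vw}\cdot e^a_{uv}$. By \eqref{ls1}, its coefficient in $e^a_{uv}\cdot e^a_{vw}$ is $1-\sigma(u,v,w)$. These numbers do not depend on $a$, because the product is $B$-invariant. For a marked triangle put $\sigma_T=\sigma(p,m,q)$. The identifications \eqref{glue1} give $\sigma_T=1-\sigma_T$ if $T$ is halving, and \eqref{glue2} gives $\sigma_T=\sigma_{T'}$ for paired triangles. Define
\[
z_{s_0}=0,\qquad z_{s_8}=1,\qquad z_u=\sigma(s_0,u,s_8)\quad\text{for the other points $u$.}
\]
We claim that \eqref{ratio} holds for every marked triangle $T=(p,m,q)$. We work in one copy and omit its index. The two central summands of $\Lg$ have weight zero, so Proposition~\ref{weights} remains true with $\Lg\otimes k$ in place of $\Ln$.

First let $u\in\{p,m\}$ with $u\ne s_0$. We show that
\begin{equation}\label{first}
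z_u=\sigma(s_0,u,q)\,z_q.
\end{equation}
For $q=s_8$ this is the definition of $z_u$. Otherwise \eqref{ls2} gives
\[
e_{uq}\cdot(e_{qs_8}\cdot e_{s_0u})-e_{qs_8}\cdot(e_{uq}\cdot e_{s_0u})=e_{us_8}\cdot e_{s_0u}.
\]
By Proposition~\ref{weights} we have $e_{qs_8}\cdot e_{s_0u}=0$ and $e_{uq}\cdot e_{s_0u}=-\sigma(s_0,u,q)e_{s_0q}$. Comparing coefficients of $e_{s_0s_8}$ yields \eqref{first}.

If $p=s_0$, then \eqref{first} for $u=m$ is the claim. If $p\ne s_0$, we use
\[
e_{s_0p}\cdot(e_{pm}\cdot e_{mq})-e_{pm}\cdot(e_{s_0p}\cdot e_{mq})=e_{s_0m}\cdot e_{mq}.
\]
By Proposition~\ref{weights} we have $e_{s_0p}\cdot e_{mq}=0$ and $e_{pm}\cdot e_{mq}=(1-\sigma_T)e_{pq}$. The coefficients of $e_{s_0q}$ give
\[
(1-\sigma_T)\bigl(1-\sigma(s_0,p,q)\bigr)=1-\sigma(s_0,m,q).
\]
Multiplying by $z_q$ and using \eqref{first}, we get $(1-\sigma_T)(z_q-z_p)=z_q-z_m$. This is \eqref{ratio}. Hence $z$ is a realization, and (c) follows from Proposition~\ref{real}.
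\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $\Lambda$ be the group generated by the elements $\exp(\pm e^a_{uv})$. It is a lattice in the simply connected Lie group of $\Ln\otimes\R$. It is $A$-invariant, since $A$ acts by signed permutations of the basis. Let $\Z^r$ act on $\Z^S$ through $B$. The maps $\Z^S\to D$ and $\Z^r\to B$ combine to an epimorphism $\pi\colon\Z^S\rtimes\Z^r\to A$. Put
\[
\Gamma=\Lambda\rtimes(\Z^S\rtimes\Z^r),
\]
where the second factor acts through $\pi$. This group is finitely generated and torsion-free. The map
\[
(\lambda,x,y)\longmapsto\bigl((\lambda,x,y),\pi(x,y)\bigr)\in G(\Q)\rtimes A
\]
is an injective homomorphism, and its image is of type $(\Lg,A)$. The class of $\Lg$ is at most $8$. The theorem now follows from Proposition~\ref{transl} and Theorem~\ref{alg}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor1}]
The pair $(\Lg,A)$ is computed from $\CS$ in polynomial time. So the solvability of $\CS$ in $\R$, or in $\Q$, reduces to the corresponding problem for groups. Conversely, let any pair $(\Lg,A)$ be given. The identities \eqref{ls1} and \eqref{ls2}, invariance under the given generators of $A$, and the conditions $\tr R(x)=0$ form a polynomial system of polynomial size in the structure constants of the product. By Theorem~\ref{seg} and Proposition~\ref{transl}, its solvability in $k$ is equivalent to the existence of an action over $k$.
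\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor2}]
For the first statement, let $\CS$ consist of an irreducible integer polynomial with a root generating $K$.

For the second, let $\CS$ be $X^2=2$, and let $M=\R^n/\Gamma$ be given by an affine crystallographic action of the corresponding group. Suppose that $M$ has an integral affine structure. A finite cover of $M$ has nilpotent fundamental group and a parallel volume form, so the structure is complete by Theorem~\ref{fgh}. We obtain an affine crystallographic action of $\Gamma$ with linear part in $\GL_n(\Z)$.

Its translation part is a cocycle in $Z^1(\Gamma,\R^n)=Z^1(\Gamma,\Q^n)\otimes\R$. Replace it by a nearby rational cocycle. The group $\Gamma_0$ still acts unipotently, so the new action extends to $G\rtimes A$ as in the proof of Proposition~\ref{transl}. The map $\theta$ of that proof depends continuously on the cocycle and therefore remains bijective. This produces an $A$-invariant left symmetric structure over $\Q$. By Theorem~\ref{alg}, $2$ would be a square in $\Q$, a contradiction.
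\end{proof}

\begin{rem}
The equation $X^2=-1$ gives a group $\Gamma$ without any affine crystallographic action, although $\Lg\otimes\mathbb{C}$ has an $A$-invariant complete left symmetric structure. So the answer to Milnor's problem is not determined by the complexification of the pair $(\Lg,A)$.
\end{rem}

\begin{thebibliography}{99}

\bibitem{BEN} Y. Benoist, \emph{Une nilvari\'et\'e non affine}, J. Differential Geom. \textbf{41} (1995), 21--52.

\bibitem{BUR} D. Burde, \emph{Affine structures on nilmanifolds}, Internat. J. Math. \textbf{7} (1996), 599--616.

\bibitem{BUR2} D. Burde, \emph{Left-symmetric algebras, or pre-Lie algebras in geometry and physics}, Cent. Eur. J. Math. \textbf{4} (2006), 323--357.

\bibitem{BUR3} D. Burde, \emph{Affine cohomology classes for filiform Lie algebras}, arXiv:2601.09466.

\bibitem{BDV} D. Burde, K. Dekimpe and K. Vercammen, \emph{Complete LR-structures on solvable Lie algebras}, J. Group Theory \textbf{13} (2010), 703--719.

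\bibitem{BG} D. Burde and F. Grunewald, \emph{Modules for certain Lie algebras of maximal class}, J. Pure Appl. Algebra \textbf{99} (1995), 239--254.

\bibitem{DEK} K. Dekimpe, \emph{Almost-Bieberbach groups: affine and polynomial structures}, Lecture Notes in Math. \textbf{1639}, Springer, 1996.

\bibitem{DO} J. Der\'e and M. Origlia, \emph{Complete post-Lie algebra structures for general $c$-step nilpotent Lie algebras}, arXiv:2612.06089.

\bibitem{FG} D. Fried and W. Goldman, \emph{Three-dimensional affine crystallographic groups}, Adv. Math. \textbf{47} (1983), 1--49.

\bibitem{FGH} D. Fried, W. Goldman and M. Hirsch, \emph{Affine manifolds with nilpotent holonomy}, Comment. Math. Helv. \textbf{56} (1981), 487--523.

\bibitem{GS} F. Grunewald and D. Segal, \emph{On affine crystallographic groups}, J. Differential Geom. \textbf{40} (1994), 563--594.

\bibitem{KM} M. Kapovich and J. Millson, \emph{On representation varieties of Artin groups, projective arrangements and the fundamental groups of smooth complex algebraic varieties}, Publ. Math. IH\'ES \textbf{88} (1998), 5--95.

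\bibitem{LEE} K. B. Lee, \emph{Aspherical manifolds with virtually $3$-step nilpotent fundamental group}, Amer. J. Math. \textbf{105} (1983), 1435--1453.

\bibitem{MIL} J. Milnor, \emph{On fundamental groups of complete affinely flat manifolds}, Adv. Math. \textbf{25} (1977), 178--187.

\bibitem{MIZ} A. Mizuhara, \emph{On a complete left symmetric algebra over a nilpotent Lie algebra}, Tensor (N.S.) \textbf{40} (1983), 144--148.

\bibitem{MN} N. E. Mn\"ev, \emph{The universality theorems on the classification problem of configuration varieties and convex polytopes varieties}, Lecture Notes in Math. \textbf{1346}, Springer, 1988, 527--543.

\bibitem{SS} M. Schaefer and D. \v{S}tefankovi\v{c}, \emph{Fixed points, Nash equilibria, and the existential theory of the reals}, Theory Comput. Syst. \textbf{60} (2017), 172--193.

\bibitem{SCH} J. Scheuneman, \emph{Affine structures on three-step nilpotent Lie algebras}, Proc. Amer. Math. Soc. \textbf{46} (1974), 451--454.

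\bibitem{SEG} D. Segal, \emph{The structure of complete left-symmetric algebras}, Math. Ann. \textbf{293} (1992), 569--578.

\end{thebibliography}

\end{document}
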